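\documentclass[12pt,reqno]{amsart}

\usepackage{a4wide}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\wh}{\widehat}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}

\numberwithin{equation}{section}

\begin{document}

\title{Thom\'ee's stability theorem in several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which trigonometric polynomials on $\T^d$ have bounded powers in $A(\T^d)$, that is, which scalar difference schemes are stable in the maximum norm. For $1<p<\infty$ we determine which matrix-valued schemes are stable in $\ell_p(\Z^d)$.
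\end{abstract}

\maketitle

\section{Introduction}

Put $\T:=\R/2\pi\Z$. A \emph{difference scheme} is an operator $u\mapsto\sum_kF_ku(\cdot+k)$ on functions $u:\Z^d\to\C^m$, where the $F_k$ are $m\times m$ matrices and only finitely many are non-zero. We identify it with its symbol
\begin{equation*}
F(\xi):=\sum_{k\in\Z^d}F_ke^{ik\cdot\xi},
\end{equation*}
write $\|F\|_{M_p}$ for its norm on $\ell_p(\Z^d;\C^m)$, and call $F$ \emph{$\ell_p$-stable} if $\sup_{n\geq0}\|F^n\|_{M_p}<\infty$. Stability in any $\ell_p$ implies stability in $\ell_2$. The latter means that $\sup_{n,\xi}\|F(\xi)^n\|<\infty$, and is described by Kreiss's matrix theorem \cite{kre}. The stability problem asks what more is needed when $p\neq2$.

If $m=1$ then $\|F\|_{M_1}$ and $\|F\|_{M_\infty}$ both equal the algebra norm $\|F\|_A:=\sum_k|F_k|$. In one variable the problem was solved by Thom\'ee in 1965, following Strang \cite{str}:
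\begin{theorem}[\cite{tho}]\label{thm.thomee}
Suppose that $m=d=1$ and $|F|\leq1$. Then $F$ is $\ell_\infty$-stable if and only if either $F$ is a monomial, or whenever $|F(\xi_0)|=1$ we have
\[
F(\xi_0+\xi)=F(\xi_0)\exp(i\alpha\xi-\beta\xi^{2r}+o(\xi^{2r}))
\]
for some real $\alpha$, some $\beta$ with $\Re\beta>0$, and some integer $r\geq1$.
\end{theorem}
The same condition governs every $p\neq2$ \cite{btw}, and systems in one variable were treated by Serdyukova \cite{ser}. In several variables there are partial results of Thom\'ee \cite{tho}, Widlund \cite{wid}, Fedoryuk \cite{fed} and Hedstrom \cite{hed}. Interest was renewed by Diaconis and Saloff-Coste \cite{ds}, and Randles and Saloff-Coste then gave a general sufficient condition:
\begin{theorem}[\cite{rs}]\label{thm.rs}
Suppose that $m=1$, $|F|\leq1$, and whenever $|F(\xi_0)|=1$ we have
\[
F(\xi_0+\xi)=F(\xi_0)\exp(i\alpha(\xi)-P(\xi)+o(\Re P(\xi))),
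\]
where $\alpha$ is a real linear form and $P$ is a polynomial, homogeneous for some positive weights in some basis, with $\Re P>0$ away from the origin. Then $F$ is $\ell_\infty$-stable.
\end{theorem}
As far as we know, no necessary and sufficient condition has been found for any $d\geq2$ and $p\neq2$, even when $m=1$. Our first result supplies one for the maximum norm.
\begin{theorem}\label{thm.A}
Suppose that $m=1$ and $|F|\leq1$. Then the following are equivalent.
\begin{enumerate}[label=(\roman*)]
\item $F$ is $\ell_\infty$-stable.
\item $\|F^n\|_A=o(\log n)$.
\item Whenever $|F(\xi_0)|=1$ there are a real linear form $\alpha$, independent real linear forms $\ell_1,\dots,\ell_k$ (with $0\leq k\leq d$), and integers $r_j\geq1$ such that, for small $\xi$,
\[
F(\xi_0+\xi)=F(\xi_0)\exp(i\alpha(\xi)-H(\xi))\quad\text{with}\quad\Re H(\xi)\asymp|H(\xi)|\asymp\sum_{j=1}^k\ell_j(\xi)^{2r_j}.
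\]
\end{enumerate}
\end{theorem}
The case $k=d$ of (iii) is the hypothesis of Theorem \ref{thm.rs}, which is therefore necessary when $|F|=1$ at only finitely many points. For $d\geq2$ one cannot replace $o$ by $O$ in (ii). The same threshold appears in Kahane's conjecture on the Beurling-Helson theorem \cite{bh}, recently proved by Ohrysko \cite{ohr}, which concerns continuous unimodular functions of one variable.

For $1<p<\infty$ the answer is different, and we can allow systems. The model here is Brenner's theorem \cite{bre} that a symmetric hyperbolic system is well posed in $L_p$, $p\neq2$, only if its coefficients commute, so that its eigenvalues are linear. Lebedev and Olevskii \cite{lo} proved a result of a similar kind for unimodular multipliers with bounded powers. Neither setting involves dissipation, and to accommodate it we need a definition.

Suppose that $f$ is analytic and not identically zero near $z_0\in\R^N$. Given any basis of $\R^N$ and weights $w_1,\dots,w_N>0$, write $t^wz:=(t^{w_1}z_1,\dots,t^{w_N}z_N)$ in that basis. There are a unique $b\geq0$ and a unique non-zero polynomial $P$ such that
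\[
f(z_0+t^wz)=t^b(P(z)+o(1))\quad\text{as }t\to0^+.
\]
We call $P$ a \emph{principal part} of $f$ at $z_0$, of \emph{degree} $b$. We call $f$ \emph{rectilinear} if the real zero set of each of its principal parts, at each point, is a finite union of linear subspaces. We apply this with $N=d+1$ to
\[
D(z):=\det(I-e^{-i\theta}F(\xi)),\qquad z=(\xi,\theta).
\]
\begin{theorem}\label{thm.B}
Suppose that $m,d\geq1$, $1<p<\infty$ and $p\neq2$. Then $F$ is $\ell_p$-stable if and only if it is $\ell_2$-stable and $D$ is rectilinear.
\end{theorem}
In particular the answer does not depend on $p$ in this range. For example, the symbol $1-\frac15((\sin\xi_2-\sin^2\xi_1)^2+\sin^6\xi_1)$ takes values in $[0,1]$ and equals $1$ only finitely often. It is unstable for every $p\neq2$, because $i\theta+\frac15(\xi_2-\xi_1^2)^2$ is a principal part of $D$ and its zero set is a parabola.

\subsection*{Notation} We write $X\lesssim Y$ for $X=O(Y)$, and $X\asymp Y$ if also $Y\lesssim X$. Implied constants, and the constants $C,c>0$, may depend on $F$, $p$ and the base point under discussion, but never on $n$ or $\delta$. We also use $\|\cdot\|_{M_p}$ for multiplier norms of more general functions on tori and on Euclidean spaces; on the latter it is invariant under affine changes of variable. A \emph{period} of a polynomial $P$ is a real $z$ with $P(z+\cdot)=P$. The periods form a linear subspace.

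\section{Proofs of Theorems \ref{thm.A} and \ref{thm.B}}\label{sec.proof}

Our starting point is the idea behind Sanders's quantitative Beurling-Helson theorem \cite{san}: replace a phase function by its graph. The algebra norm of the graph is controlled by an average of the norms of the powers, and this forces the graph to be a coset.

Here the phases are the arguments of the unimodular eigenvalues $\mu_j(\xi)$ of $F(\xi)$. They are many-valued and need not be smooth, but their graph is simply the zero set $\Gamma\subset\T^{d+1}$ of $D$. If $F$ is $\ell_2$-stable and $0<\delta<1$, then
\begin{equation*}
g_\delta(z):=\sum_{n\geq0}\frac{\delta}{(1+\delta)^{n+1}}e^{-in\theta}\tr F(\xi)^n=\sum_{j=1}^m\frac{\delta}{\delta+1-e^{-i\theta}\mu_j(\xi)}
\end{equation*}
is an indicator function of $\Gamma$, counted with multiplicity and smoothed at scale $\delta$. We have $|g_\delta|\leq m$ and, just as in \cite{san},
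\begin{equation}\label{eqn.graph}
\|g_\delta\|_{M_p}\leq m\sum_{n\geq0}\frac{\delta}{(1+\delta)^{n+1}}\|F^n\|_{M_p}.
\end{equation}

For stable scalar $F$ and $p=1$, letting $\delta\to0$ and applying Cohen's idempotent theorem puts $\Gamma$ in the coset ring; this is essentially a theorem of Schreiber \cite{sch}. It is not enough, since $\Gamma$ may be a single point for an unstable scheme. We therefore show that the graph is made of cosets under every magnification, which is what the principal parts record. At this step \cite{san} uses the Balog-Szemer\'edi-Gowers and Freiman theorems. Analyticity lets us use direct arguments instead, which give the sharp logarithm and also work for $p$ close to $2$.

There are four ingredients, proved in \S\S\ref{sec.newton}--\ref{sec.marc}.

\begin{lemma}\label{lem.normal}
Suppose that $f$ is analytic and not identically zero near $0\in\R^N$, that $f(0)=0$, and that every real zero of every principal part of $f$ at $0$ is a period of that principal part. Then there are independent real linear forms $\ell_j$ and integers $k_j\geq1$ such that $|f|\asymp\sum_j|\ell_j|^{k_j}$ near $0$.
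\end{lemma}

\begin{proposition}\label{prop.log}
Suppose that $m=1$, $|F|\leq1$, and some principal part of $D$ has a real zero that is not a period. Then $\|g_\delta\|_A\gtrsim\log\delta^{-1}$ for all small $\delta$.
\end{proposition}

\begin{proposition}\label{prop.bes}
Suppose that $F$ is $\ell_2$-stable and $\sup_{0<\delta<1}\|g_\delta\|_{M_p}<\infty$ for some $p\in(1,\infty)\setminus\{2\}$. Then $D$ is rectilinear.
\end{proposition}

\begin{proposition}\label{prop.suff}
Suppose that $F$ is $\ell_2$-stable and $D$ is rectilinear. Then $F$ is $\ell_p$-stable for all $1<p<\infty$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm.B}]
If $F$ is $\ell_p$-stable then it is $\ell_2$-stable, and by (\ref{eqn.graph}) Proposition \ref{prop.bes} applies. The converse is Proposition \ref{prop.suff}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.A}]
Clearly (i) implies (ii). Assume (ii), so that $\|g_\delta\|_A=o(\log\delta^{-1})$ by (\ref{eqn.graph}). Suppose that $F(\xi_0)=e^{i\theta_0}$ and write
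\[
F(\xi_0+\xi)=\exp(i\theta_0-R(\xi)+iS(\xi)),
\]
where $R\geq0$ and $S$ are real analytic and vanish at $0$. Let $\alpha$ be the derivative of $S$ at $0$. The function $f(\xi,\theta):=D(\xi_0+\xi,\theta_0+\theta)$ has $|f|\asymp R+|S-\theta|$, and its derivative at $0$ is $i(\theta-\alpha(\xi))$.

By Proposition \ref{prop.log}, Lemma \ref{lem.normal} applies to $f$. The kernel of the derivative is the common kernel of those $\ell_j$ with $k_j=1$. Hence there is exactly one such form, and it is a multiple of $\theta-\alpha(\xi)$. Subtracting multiples of it from the other forms changes the sum by a bounded factor, so after relabelling
\[
R(\xi)+|S(\xi)-\theta|\asymp|\theta-\alpha(\xi)|+\sum_{j=1}^k|\ell_j(\xi)|^{k_j}.
\]
Taking $\theta=\alpha(\xi)$ shows that $H:=R-i(S-\alpha)$ has $|H|\asymp\sum_j|\ell_j|^{k_j}$. Taking $\theta=S(\xi)$ shows that $R\gtrsim\sum_j|\ell_j|^{k_j}$. Since $R$ is analytic and non-negative the $k_j$ are even, and we have (iii).

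The implication from (iii) to (i) is the usual rescaling argument, as in \cite{tho,rs}. By a partition of unity it suffices to bound $\|\chi F^n\|_A$ for $\chi$ smooth and supported close to a given $\xi_0$. If $|F(\xi_0)|<1$ then each derivative of $\chi F^n$ decays exponentially in $n$. Otherwise it suffices to bound the $L_1(\R^d)$-norm of the Fourier transform of $\chi e^{-nH}$, and this norm is invariant under linear changes of variable. Take coordinates $(x,y)$ centred at $\xi_0$ with $x_j=\ell_j$, and put $w_j:=1/2r_j$. The upper bound on $|H|$ forces $w\cdot\beta\geq1$ for every monomial $x^\beta y^\gamma$ of $H$. Thus $H$ is a finite sum of terms $x^\beta H_\beta$ with $w\cdot\beta\geq1$ and $H_\beta$ analytic. It follows that, where $\chi(n^{-w}x,y)\neq0$, each derivative of $nH(n^{-w}x,y)$ is bounded by a fixed polynomial in $x$, while its real part is $\gtrsim\sum_jx_j^{2r_j}$. So the functions $(\chi e^{-nH})(n^{-w}x,y)$ form a bounded subset of the Schwartz space, and (i) follows.
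\end{proof}

Two examples show the limits of these results. Put $a_j:=\sin^2(\xi_j/2)$. First, $F=1-a_1a_2$ fails (iii) at the origin, but $\|F^n\|_A=O(\log n)$. To see this, cut $\T^2$ smoothly into the strip $|\xi_1|\lesssim n^{-1/2}$ and $O(\log n)$ dyadic strips $|\xi_1|\asymp\rho$. Each piece of $F^n$ is bounded in the Schwartz space in the variables $\xi_1/\rho$ and $\rho\sqrt n\,\xi_2$, where $\rho=n^{-1/2}$ for the first strip. The same $F$ is $\ell_p$-stable for $1<p<\infty$ by Marcinkiewicz's theorem, so these $p$ really differ from $p=\infty$ once $d\geq2$.

Secondly, put $q:=\frac12(a_1+a_2)$ and consider the $\ell_2$-stable symbols
\[
\begin{pmatrix}1-q&0\\0&1\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}1-q&a_1\\0&1\end{pmatrix},
\]
which have the same $D$. The first is $\ell_\infty$-stable. The second is not, since the corner entries of its powers converge to the discontinuous function $a_1/q$. So no condition on $D$ can describe stability of systems in the maximum norm, and we do not settle that case.

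\section{Newton's polyhedron}\label{sec.newton}

This section turns information about principal parts into estimates. The first proof lowers the weights in stages, a familiar device which appears, for instance, in Schulz's normal form for convex functions \cite{schu}.

\begin{proof}[Proof of Lemma \ref{lem.normal}]
We construct linear coordinates $(x,y)$, weights $w_j$ for the $x_j$, and a common weight $\nu\leq\min_jw_j$ for the remaining coordinates $y$. We require that the corresponding principal part has degree $1$, is a function $P(x)$ of $x$ alone, and vanishes only at $x=0$. To begin, there are no $x$-coordinates, $P=0$ and $\nu=\infty$.

Suppose that $f$ has a monomial $x^\beta y^\gamma$ with $w\cdot\beta<1$; necessarily $\gamma\neq0$. Let $\nu'$ be the maximum of $(1-w\cdot\beta)/|\gamma|$ over such monomials. It is attained since there are finitely many possible $\beta$, and $0<\nu'<\nu$. The principal part $P'$ for the weights $(w,\nu')$ has degree $1$, depends on $y$, and satisfies $P'(x,0)=P(x)$.

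By hypothesis the zero set of $P'$ is its space of periods $V$. This is invariant under the dilations, so it is the sum of its intersections with $\{x=0\}$ and $\{y=0\}$. The second intersection is trivial, so $V$ is a subspace of $\{x=0\}$, and it is proper because $P'$ depends on $y$. Change the $y$-coordinates to make $V$ a coordinate subspace, and add those that vanish on $V$ to the list of $x$-coordinates, with weight $\nu'$. The requirements now hold with $P'$ and $\nu'$, and there are more $x$-coordinates than before.

After at most $N$ steps every monomial of $f$ has $w\cdot\beta\geq1$. Then
\[
f(x,y)=P(x)+o\Big(\sum_j|x_j|^{1/w_j}\Big)\quad\text{as }(x,y)\to0,
\]
and $|P(x)|\asymp\sum_j|x_j|^{1/w_j}$ by homogeneity. Each $1/w_j$ is an integer because $P$ does not vanish on the $x_j$-axis.
\end{proof}

The second lemma says that a rectilinear function varies slowly away from finitely many hyperplanes. For a finite set $\cL$ of real linear forms on $\R^N$, write
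\[
K(z):=\{v\in\R^N:|\ell(v)|\leq|\ell(z)|\text{ for all }\ell\in\cL\}.
\]
\begin{lemma}\label{lem.slow}
Suppose that $f$ is rectilinear near $0\in\R^N$. Then there are a finite spanning set $\cL$ of linear forms and $C\geq1$ such that $|f(z+v)|\leq C|f(z)|$ whenever $|z|\leq C^{-1}$ and $v\in K(z)$.
\end{lemma}
\begin{proof}
Suppose not. For each pair $(\cL,C)$ choose a counterexample $(z,v)$, and take all limits along an ultrafilter containing the tails of the directed set of such pairs. Then $z\to0$, and for each fixed form $\ell$ we eventually have $|\ell(v)|\leq|\ell(z)|$.

Choose orthonormal vectors $e_1,e_2,\dots$ as follows. Given $e_1,\dots,e_j$, let $z'$ be the component of $z$ orthogonal to them. Stop if $z'$ is eventually $0$, and otherwise put $e_{j+1}:=\lim z'/|z'|$. Eventually, then,
\[
z=\sum_{j=1}^k\lambda_je_j\quad\text{and}\quad v=\sum_{j=1}^kv_je_j,\quad\text{where }\lambda_j>0,\ |v_j|\leq\lambda_j,\ \lambda_1\to0,\ \frac{\lambda_{j+1}}{\lambda_j}\to0.
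\]
Expand $f(\sum_jy_je_j)=\sum_\beta c_\beta y^\beta$. This series is not zero, as $f(z+v)\neq0$. Let $B$ be the set of coordinatewise minimal $\beta$ with $c_\beta\neq0$, which is finite by Dickson's lemma. Then the series equals $\sum_{\beta\in B}y^\beta U_\beta(y)$ with $U_\beta$ analytic and $U_\beta(0)=c_\beta$. Let $\beta_0\in B$ eventually maximise $\lambda^\beta$, and let $B_0$ consist of those $\beta\in B$ with $\lim\lambda^{\beta-\beta_0}>0$. We have $|f(z+v)|\lesssim\lambda^{\beta_0}$, so it is enough to show that $f(z)/\lambda^{\beta_0}$ has a non-zero limit.

Write $(-\log\lambda_j)_j=u+w$, with $u$ in the span of $B_0-\beta_0$ and $w$ orthogonal to it. By the definition of $B_0$ the vector $u$ converges; put $y_j:=\lim e^{-u_j}>0$. Then
\[
\lim\frac{f(z)}{\lambda^{\beta_0}}=\frac{P(y)}{y^{\beta_0}},\quad\text{where }P(y):=\sum_{\beta\in B_0}c_\beta y^\beta.
\]
Since $u$ is bounded, eventually $0<w_1<\dots<w_k$ and $w\cdot\beta>w\cdot\beta_0$ for all $\beta\in B\setminus B_0$. Fix one such $w$, extend $e_1,\dots,e_k$ to a basis, and give the new coordinates weights larger than $w\cdot\beta_0$. This exhibits $P$ as a principal part of $f$.

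If $P(y)=0$ then the analytic curve $t\mapsto t^wy$ lies in the zero set of $P$, and so lies in one of its constituent subspaces. The weights are distinct and the $y_j$ are non-zero, so the curve spans $\R^k$. This would make $P=0$, which it is not.
\end{proof}

\section{The Littlewood-Paley decomposition}\label{sec.lp}

To prove Proposition \ref{prop.log} we find about $\log\delta^{-1}$ parallel lines on which $g_\delta$ oscillates at different scales. Different scales need different Fourier coefficients.

\begin{proof}[Proof of Proposition \ref{prop.log}]
Let $P$ be the principal part, taken at $z_0$ with weights $w$, and let $z_1$ be the zero that is not a period. The degree of $P$ is positive, and we rescale $w$ to make it $1$. Write $\|z\|_w:=\sum_j|z_j|^{1/w_j}$. There is $\eta>0$ with $D(z_0+z)=P(z)+O(\|z\|_w^{1+\eta})$ for small $z$. Hence, with $\epsilon:=\eta/(2+2\eta)$,
\begin{equation}\label{eqn.approx}
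\delta^{-1}D(z_0+\delta^wz)=P(z)+O(\delta^{\eta/2})\quad\text{whenever }\|z\|_w\lesssim\delta^{-\epsilon}.
\end{equation}
Expand $P(z_1+y)=\sum_\beta c_\beta y^\beta$. We have $c_0=0$, and the terms with $w\cdot\beta\geq1$ add up to $P(y)$. As $z_1$ is not a period,
\[
\kappa:=\max\{(1-w\cdot\beta)/|\beta|:c_\beta\neq0\}>0.
\]
By homogeneity
\[
P(\lambda^wz_1+\lambda^{-\kappa}y)=\sum_\beta c_\beta\lambda^{1-w\cdot\beta-\kappa|\beta|}y^\beta,
\]
which converges as $\lambda\to\infty$ to a non-zero polynomial with no constant term. Choose $v$ so that the restriction $q(s)$ of this limit to the line $y=sv$ is not constant. Since $\Re D\geq0$ we have $\Re q\geq0$.

Thus $1/(1+q)$ is bounded and non-constant, so its Fourier transform is not supported at the origin. There is therefore a Schwartz function $\psi$, with $\wh\psi$ compactly supported in $\R\setminus\{0\}$, such that $\int\psi/(1+q)=1$.

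Now $g_\delta=1/(1+\delta^{-1}D)$ and $|g_\delta|\leq1$. By (\ref{eqn.approx}) there is $\lambda_0$ such that, for all small $\delta$ and all $\lambda_0\leq\lambda\leq\delta^{-\epsilon}$,
\[
\frac12\leq\left|\int\psi(s)g_\delta\big(z_0+\delta^w(\lambda^wz_1+\lambda^{-\kappa}sv)\big)\dd s\right|\leq\sum_{k\in\Z^{d+1}}|\wh{g_\delta}(k)|\,\big|\wh\psi(-\lambda^{-\kappa}k\cdot\delta^wv)\big|.
\]
Let $\lambda$ run through a geometric progression with a large fixed ratio. Each $k$ then contributes for at most one $\lambda$, and summing gives $\|g_\delta\|_A\gtrsim\log\delta^{-1}$.
\end{proof}

The proof also works with $\delta=1/n$, with $(1-D)^n=e^{-in\theta}F^n$ in place of $g_\delta$, and with $e^{-q}$ in place of $1/(1+q)$. So if (iii) of Theorem \ref{thm.A} fails then $\|F^n\|_A\gtrsim\log n$ for every large $n$.

\section{Besicovitch's construction}\label{sec.bes}

The two lemmas of this section are the two halves of Fefferman's argument for the ball multiplier \cite{fef}, the first being a form of the lemma he credits to Meyer. The remaining task is to find a rotating family of multipliers inside $g_\delta$.

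Scalar multipliers have the same norm for conjugate exponents, so we fix $1<p<2$. Call a finite family $(f_j)$ of bounded functions on $\R^2$ \emph{$C$-bounded} if the associated multiplier operators $T_j$ satisfy
\[
\Big\|\Big(\sum_j|T_jh_j|^2\Big)^{1/2}\Big\|_p\leq C\Big\|\Big(\sum_j|h_j|^2\Big)^{1/2}\Big\|_p\quad\text{for all }h_j\in L_2\cap L_p.
\]
By Plancherel's theorem and Fatou's lemma this property passes to uniformly bounded almost everywhere limits.

\begin{lemma}\label{lem.meyer}
Suppose that $g\in A(\T^N)$, that $z_j\in\R^N$, and that $L:\R^2\to\R^N$ is linear. Then $(g(z_j+L\,\cdot))_j$ is $\|g\|_{M_p}$-bounded.
\end{lemma}
\begin{proof}
The group $\Z^N$ acts isometrically on $L_p(\R^2;\ell_2)$ by $U_k(h_j):=(e^{ik\cdot z_j}h_j(\cdot+L^tk))$, and the operator to be bounded is $\sum_k\wh g(k)U_k$. Using Gaussian variables, this space embeds isometrically in a scalar $L_p$-space. The transference principle \cite{cw} therefore bounds the operator by the norm of convolution with $\wh g$ on $\ell_p(\Z^N)$.
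\end{proof}

\begin{lemma}\label{lem.kakeya}
Suppose that $\phi$ is a bounded non-constant rational function on $\R$. Then there is no $C$ for which all finite families $(\sigma,\tau)\mapsto\phi(\tau-y_j\sigma)$, with $y_j\in\R$, are $C$-bounded.
\end{lemma}
\begin{proof}
Suppose there were. By partial fractions $\phi(\tau)=a+\int k(r)e^{ir\tau}\dd r$ for some non-zero $k\in L_1$. A common dilation or translation of the multipliers preserves $C$-boundedness. Dilating, we may assume that $2$ is in the support of $k$. Then integrating translates against a suitable Schwartz function, and changing $C$, we may assume that $a=0$, that $k$ is supported in $[1.99,2.01]$, and that $\int k=1$. The operators are now
\[
T_jh=\int k(r)h(\cdot+r(-y_j,1))\dd r.
\]

We use Besicovitch's construction in the form \cite[Chapter X, Theorem 1]{st93}. For each $\epsilon>0$ there are finitely many rectangles $R_j$ of length $1$ and total area $1$ whose union has area less than $\epsilon$, and whose translates $\widetilde R_j$, by two units along their long sides, are disjoint. By pigeonholing and rotating, we may keep a subfamily of total area at least an absolute constant $c$ in which these translations are in directions $(y_j,-1)$ with $|y_j|\leq1/100$. Then $T_j1_{R_j}=1$ on the middle half of $\widetilde R_j$. By H\"older's inequality
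\[
\frac c2\leq C^p\int\Big(\sum_j1_{R_j}\Big)^{p/2}\leq C^p\epsilon^{1-p/2},
\]
which is false for small $\epsilon$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.bes}]
Let $P$ be a principal part of $D$ at $z_0$, with weights $w$ and real zero set $Z$. We claim that $Z$ contains the affine hull of every analytic arc in $Z$.

This suffices. Being semialgebraic, $Z$ is a finite union of analytic images of Euclidean spaces \cite[\S2.9]{bcr}. Each of these contains an analytic arc with the same affine hull as itself, namely the image of a polynomial curve through finitely many suitable points. So $Z$ is a finite union of affine subspaces. The maximal ones are permuted by the connected group of dilations $t^w$, so each is invariant and contains the origin.

Suppose, then, that $\gamma$ is an analytic arc in $Z$ with affine hull $W$, and that $P$ does not vanish identically on $W$. Let $W_0:=W-W$. Write
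\[
X(z,\delta):=\det((1+\delta)I-e^{-i\theta}F(\xi))=\sum_{l=0}^ma_l(z)\delta^l,
\]
so that $a_0=D$, $a_m=1$ and $g_\delta=\delta\,\partial_\delta X/X$.

\emph{Magnifying along the arc.} Discard those $l$ for which $a_l(z_0+t^wz)=0$ for all $t>0$ and $z\in W$. There is $\eta_0>0$ such that for the others
\[
a_l(z_0+t^wz)=t^{b_l}(A_l(z)+O(t^{\eta_0}))
\]
locally uniformly in $z\in W$, where $b_l\geq0$ and $A_l$ is a non-zero polynomial on $W$. In particular $A_0=P|_W$. Passing to a subarc, which does not change $W$, we may assume that $A_l$ vanishes to the same order $n_l$ at every point $\gamma(x)$. Let $B_{l,x}$ be its Taylor term of order $n_l$ at $\gamma(x)$. This is a non-zero homogeneous polynomial on $W_0$ and depends analytically on $x$. The derivatives of $A_l$ of order $n_l-1$ vanish along $\gamma$, and differentiating this in $x$ shows that
\begin{equation}\label{eqn.tangent}
\gamma'(x)\text{ is a period of }B_{l,x}.
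\end{equation}
Fix $\eta>0$ with $\eta n_l<\eta_0$ for all $l$, and put $\nu_l:=b_l+\eta n_l$. For $u\in W_0$,
\[
a_l\big(z_0+t^w(\gamma(x)+t^\eta u)\big)=t^{\nu_l}(B_{l,x}(u)+o(1))\quad\text{as }t\to0.
\]

\emph{Choosing $\delta$.} Let $k$ be least with $\nu_k=0$; it exists since $a_m=1$. Then $n_k=0$, whereas $n_0\geq1$. So the lower convex hull of the points $(l,\nu_l)$, $l\leq k$, has an edge $E$ whose endpoints have different values of $n_l$. Its slope $-\kappa$ is negative, and $\nu_l+\kappa l$ is minimised over all $l\leq m$ exactly on $E$. Put
\[
Q_x(u,s):=\sum_{(l,\nu_l)\in E}B_{l,x}(u)s^l\quad\text{and}\quad\Phi_x(u,s):=\frac{s\,\partial_sQ_x(u,s)}{Q_x(u,s)}.
\]
Whenever $s>0$ and $Q_x(u,s)\neq0$ we have
\begin{equation}\label{eqn.limit}
g_{st^\kappa}\big(z_0+t^w(\gamma(x)+t^\eta u)\big)\to\Phi_x(u,s)\quad\text{as }t\to0.
\end{equation}
If $\Phi_x$ were independent of $u$ then $Q_x$ would be a function of $u$ times a function of $s$. This is impossible, because its extreme coefficients are homogeneous of different degrees.

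\emph{Finding the rotation.} The vectors $\gamma^{(r)}(x)$, $r\geq1$, span $W_0$. So there is a least $r$ for which the derivative of $\Phi_x$ in the direction $\gamma^{(r+1)}(x)$ is not identically zero in $(x,u,s)$, and $r\geq1$ by (\ref{eqn.tangent}). Put $v:=\gamma^{(r)}$. Then $\Phi_x$ is invariant under translation of $u$ by multiples of $v(x)$. Moreover there are $x_0$, $u_0$ and $s>0$ such that $Q_{x_0}(u_0,s)\neq0$ and
\[
\phi(\tau):=\Phi_{x_0}(u_0+\tau v'(x_0),s)
\]
is not constant. It is rational, and it is bounded by (\ref{eqn.limit}).

Take any finitely many $y_j\in\R$. For small $h>0$ put $x_j:=x_0+hy_j$, so that $Q_{x_j}(u_0,s)\neq0$. Apply (\ref{eqn.limit}) with $x=x_j$ and $u=u_0+\tau v'(x_0)+\sigma h^{-1}v(x_0)$; it holds for almost all $(\sigma,\tau)$. By Lemma \ref{lem.meyer} the limits form a $C$-bounded family, where $C:=\sup_\delta\|g_\delta\|_{M_p}$. By invariance under $v(x_j)$ they are equal almost everywhere to
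\[
\Phi_{x_j}\Big(u_0+\tau v'(x_0)-\sigma\frac{v(x_j)-v(x_0)}h,s\Big).
\]
As $h\to0$ these converge boundedly and almost everywhere to $\phi(\tau-y_j\sigma)$. This contradicts Lemma \ref{lem.kakeya}, and the claim is proved.
\end{proof}

\section{Marcinkiewicz's multiplier theorem}\label{sec.marc}

It remains to prove Proposition \ref{prop.suff}. We estimate the resolvent on $\T^{d+1}$ and then integrate out $\theta$, as is usual in proofs of the Kreiss matrix theorem \cite{lt}. For $K\subset\R^N$ write $K_\C:=K+iK$. We first need a soft inequality of Tur\'an type.

\begin{lemma}\label{lem.turan}
Suppose that $f$ is a trigonometric polynomial on $\R^N$, $M\geq1$ and $z\in\C^N$. With constants depending only on $f$ and $M$:
\begin{enumerate}[label=(\roman*)]
\item $|f(z+\zeta v)|\lesssim\sup_{1/2\leq s\leq1}|f(z+sv)|$ for $v\in\C^N$ and $\zeta\in\C$ with $|v|,|\zeta|\leq M$;
\item $\sup_{z+MK_\C}|f|\lesssim\sup_{z+K}|f|$ for symmetric convex $K\subset\R^N$ of diameter at most $M$.
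\end{enumerate}
\end{lemma}
\begin{proof}
The function $\zeta\mapsto f(z+\zeta v)$ solves a monic linear differential equation of fixed order with bounded constant coefficients. A non-zero solution of such an equation cannot vanish on $[1/2,1]$, so (i) follows by compactness in the coefficients and the normalised initial data. For (ii), take $v_1,v_2\in K$ and apply (i), with $2M$ for $M$, first in the direction $v_2/2$ and then in the direction $v_1/2$.
\end{proof}

Assume now that $F$ is $\ell_2$-stable and $D$ is rectilinear. Fix a base point $(\xi_0,\theta_0)$, and move it to $0$ by replacing $F$ with $e^{-i\theta_0}F(\xi_0+\cdot)$. Let $\cL$ be given by Lemma \ref{lem.slow} for $D$, and let $\omega$ be the unit vector in the $\theta$-direction. Scale the forms so that $\ell(\omega)\in\{0,1\}$. Those with $\ell(\omega)=1$ are $\theta-\alpha_j(\xi)$ for some linear forms $\alpha_1,\dots,\alpha_k$, where $k\geq1$. Put
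\[
\rho(z):=\min_j|\theta-\alpha_j(\xi)|\quad\text{and}\quad\cR(z):=(I-e^{-i\theta}F(\xi))^{-1}=\frac{J(z)}{D(z)},
\]
where the adjugate $J$ is a matrix of trigonometric polynomials. Summing the geometric series, $\ell_2$-stability gives
\begin{equation}\label{eqn.kreiss}
\|\cR(z-i\zeta\omega)\|\lesssim\zeta^{-1}\quad\text{for real }z\text{ and }0<\zeta\leq1.
\end{equation}

\begin{lemma}\label{lem.resolvent}
There is $c>0$ such that if $z\in\R^{d+1}$ and $\delta>0$ are small, then on the set $z-i\delta\omega+cK(z)_\C$ we have $D\neq0$ and $\|\cR\|\lesssim(\delta+\rho(z))^{-1}$.
\end{lemma}
\begin{proof}
Put $\delta':=\delta+\rho(z)$, $\Delta:=|D(z-i\delta\omega)|>0$, and
\[
K':=\{v\in\R^{d+1}:|\ell(v)|\leq|\ell(z)|+\delta\ell(\omega)\text{ for all }\ell\in\cL\}.
\]
Then $K'$ contains $K(z)$ and $\delta'\omega$. Choose $s\in[-\delta,\delta]$ so that $z':=z+s\omega$ has $\rho(z')\geq\delta/2k$. This ensures that $K'\subset CK(z')$. By Lemmas \ref{lem.slow} and \ref{lem.turan}(ii), $|D|\lesssim|D(z')|$ on $z+3K'_\C$. If $|\mu|\leq1$ then $|1-e^{-\delta}\mu|\geq\delta/2$, and so $|1-e^{-is}\mu|\leq5|1-e^{-\delta}\mu|$. Multiplying over the eigenvalues of $e^{-i\theta}F(\xi)$ gives $|D(z')|\lesssim\Delta$. Hence
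\begin{equation}\label{eqn.upper}
|D|\lesssim\Delta\quad\text{on }z+3K'_\C.
\end{equation}
By Schwarz's lemma on complex lines through $z-i\delta\omega$, there is $c\in(0,1)$ such that $|D|\geq\Delta/2$ on $z-i\delta\omega+cK'_\C$.

For $v\in K'$ and $\delta'/2\leq\zeta\leq\delta'$, (\ref{eqn.kreiss}) and (\ref{eqn.upper}) give $\|J(z+v-i\zeta\omega)\|\lesssim\Delta/\delta'$. Lemma \ref{lem.turan}(i), in the direction $-i\delta'\omega$, gives the same bound on $z+K'$. Lemma \ref{lem.turan}(ii) extends it to $z+2K'_\C$, which contains $z-i\delta\omega+cK'_\C$. Dividing by $D$ finishes the proof.
\end{proof}

We use Marcinkiewicz's theorem \cite[Chapter IV, \S6]{st70} in the following form: if $|y^\beta\partial^\beta f(y)|\leq1$ off the coordinate hyperplanes of $\R^d$ for all $\beta\in\{0,1\}^d$, then $\|f\|_{M_p}\lesssim1$ for $1<p<\infty$. We also use that half-spaces have uniformly bounded $M_p$-norm.

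\begin{lemma}\label{lem.marc}
Suppose that $\mathcal A$ is a finite set of real affine functions $\ell$ on $\R^d$ whose linear parts $\dot\ell$ span, and that $E\subset\R^d$ is a polyhedron. Suppose that $f$ is meromorphic on $\C^d$ and, for each $\xi\in E$, is bounded by $1$ on
\[
\xi+c\{v\in\R^d:|\dot\ell(v)|\leq|\ell(\xi)|\text{ for all }\ell\in\mathcal A\}_\C.
\]
Then $\|f1_E\|_{M_p}$ is bounded in terms of $p$, $c$, $|\mathcal A|$, the linear parts $\dot\ell$, and the number of faces of $E$.
\end{lemma}
\begin{proof}
Discard the constant functions in $\mathcal A$. Subdividing $E$ and ignoring null sets, we may assume that each $\ell$ has a fixed strict sign on $E$ and that the $|\ell|$ are in a fixed order there. Go through $\mathcal A$ in increasing order of $|\ell|$, keeping a function if its linear part is independent of those already kept. After changing signs this gives affine coordinates $y_1,\dots,y_d$ that are positive on $E$.

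Each $\dot\ell$ is a combination of those $\dot y_j$ for which $y_j\leq|\ell|$ on $E$. So $f$ is holomorphic and bounded by $1$ on a polydisc with radii $c'y_j$ about each point of $E$. Mollifying in the variables $\log y_j$, choose $\chi$ equal to $1$ on $E$, supported in the polydiscs with half these radii, and with $|y^\beta\partial^\beta\chi|\lesssim1$. Cauchy's estimates show that Marcinkiewicz's theorem applies to $\chi f$. Finally $f1_E=\chi f1_E$, and $1_E$ is a product of boundedly many half-space multipliers.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.suff}]
Let $n$ be large and put $\delta:=1/n$. Expanding $\cR^2$ as a power series in $e^{-i\theta}$,
\[
F(\xi)^n=\frac{e}{2\pi(n+1)}\int_\T e^{in\theta}\cR(\xi,\theta-i\delta)^2\dd\theta.
\]
By compactness we may partition $\T^{d+1}$, independently of $n$, into finitely many small boxes, on each of which Lemma \ref{lem.resolvent} holds for some base point. Partition each box further into polyhedra $E$ on which a single $\alpha=\alpha_j$ attains the minimum defining $\rho$.

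An $M_p$-multiplier on $\R^d$ supported in a cube of side $\pi$ periodises to an $M_p$-multiplier on $\T^d$, with at most a constant factor lost in the norm \cite{jod}. So it suffices to bound the contribution of each $E$ as a multiplier on $\R^d$. Substituting $\theta=\alpha(\xi)+s$, this contribution is a bounded multiple of
\[
\frac{e^{in\alpha(\xi)}}n\int e^{ins}1_{E_s}(\xi)\cR(\xi,\alpha(\xi)+s-i\delta)^2\dd s,\quad\text{where }E_s:=\{\xi:(\xi,\alpha(\xi)+s)\in E\}.
\]
On the slice $E_s$ we have $\rho=|s|$. Apply Lemma \ref{lem.marc} entrywise with the affine functions $\xi\mapsto\ell(\xi,\alpha(\xi)+s)$, $\ell\in\cL$, whose linear parts span and do not depend on $s$. By Lemma \ref{lem.resolvent} the integrand has $M_p$-norm $\lesssim(\delta+|s|)^{-2}$. The factor $e^{in\alpha(\xi)}$ acts as a translation, so the contribution has norm
\[
\lesssim\frac1n\int_\R\frac{\dd s}{(\delta+|s|)^2}=2.\qedhere
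\]
\end{proof}

\begin{thebibliography}{BTW75}

\bibitem[BH53]{bh} A.~Beurling and H.~Helson. Fourier-Stieltjes transforms with bounded powers. \emph{Math. Scand.}, 1:120--126, 1953.

\bibitem[BCR98]{bcr} J.~Bochnak, M.~Coste and M.-F.~Roy. \emph{Real algebraic geometry}. Springer, 1998.

\bibitem[Bre66]{bre} P.~Brenner. The Cauchy problem for symmetric hyperbolic systems in $L_p$. \emph{Math. Scand.}, 19:27--37, 1966.

\bibitem[BTW75]{btw} P.~Brenner, V.~Thom\'ee and L.~B.~Wahlbin. \emph{Besov spaces and applications to difference methods for initial value problems}. Lecture Notes in Math. 434. Springer, 1975.

\bibitem[CW77]{cw} R.~R.~Coifman and G.~Weiss. \emph{Transference methods in analysis}. CBMS Regional Conference Series 31. Amer. Math. Soc., 1977.

\bibitem[DS14]{ds} P.~Diaconis and L.~Saloff-Coste. Convolution powers of complex functions on $\Z$. \emph{Math. Nachr.}, 287:1106--1130, 2014.

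\bibitem[Fed67]{fed} M.~V.~Fedoryuk. On the stability in $C$ of the Cauchy problem for difference and partial differential equations. \emph{USSR Comput. Math. Math. Phys.}, 7(3), 1967.

\bibitem[Fef71]{fef} C.~Fefferman. The multiplier problem for the ball. \emph{Ann. of Math. (2)}, 94:330--336, 1971.

\bibitem[Hed67]{hed} G.~W.~Hedstrom. Norms of powers of absolutely convergent Fourier series in several variables. \emph{Michigan Math. J.}, 14:493--495, 1967.

\bibitem[Jod70]{jod} M.~Jodeit. Restrictions and extensions of Fourier multipliers. \emph{Studia Math.}, 34:215--226, 1970.

\bibitem[Kre62]{kre} H.-O.~Kreiss. \"Uber die Stabilit\"atsdefinition f\"ur Differenzengleichungen die partielle Differentialgleichungen approximieren. \emph{BIT}, 2:153--181, 1962.

\bibitem[LO06]{lo} V.~V.~Lebedev and A.~M.~Olevskii. $L^p$-Fourier multipliers with bounded powers. \emph{Izv. Math.}, 70:549--585, 2006.

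\bibitem[LT84]{lt} R.~J.~LeVeque and L.~N.~Trefethen. On the resolvent condition in the Kreiss matrix theorem. \emph{BIT}, 24:584--591, 1984.

\bibitem[Ohr26]{ohr} P.~Ohrysko. A proof of Kahane's conjecture in the Wiener algebra. 2026, arXiv:2610.14981.

\bibitem[RS17]{rs} E.~Randles and L.~Saloff-Coste. Convolution powers of complex functions on $\Z^d$. \emph{Rev. Mat. Iberoam.}, 33:1045--1121, 2017.

\bibitem[San26]{san} T.~Sanders. The quantitative Beurling-Helson theorem. 2026, arXiv:2604.07324.

\bibitem[Sch70]{sch} B.~M.~Schreiber. Measures with bounded convolution powers. \emph{Trans. Amer. Math. Soc.}, 151:405--431, 1970.

\bibitem[Sch91]{schu} H.~Schulz. Convex hypersurfaces of finite type and the asymptotics of their Fourier transforms. \emph{Indiana Univ. Math. J.}, 40:1267--1275, 1991.

\bibitem[Ser67]{ser} S.~I.~Serdyukova. On the stability in the uniform metric of systems of difference equations. \emph{USSR Comput. Math. Math. Phys.}, 7(3), 1967.

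\bibitem[Ste70]{st70} E.~M.~Stein. \emph{Singular integrals and differentiability properties of functions}. Princeton University Press, 1970.

\bibitem[Ste93]{st93} E.~M.~Stein. \emph{Harmonic analysis: real-variable methods, orthogonality, and oscillatory integrals}. Princeton University Press, 1993.

\bibitem[Str62]{str} G.~Strang. Polynomial approximation of Bernstein type. \emph{Trans. Amer. Math. Soc.}, 105:525--535, 1962.

\bibitem[Tho65]{tho} V.~Thom\'ee. Stability of difference schemes in the maximum-norm. \emph{J. Differential Equations}, 1:273--292, 1965.

\bibitem[Wid66]{wid} O.~B.~Widlund. Stability of parabolic difference schemes in the maximum norm. \emph{Numer. Math.}, 8:186--202, 1966.

\end{thebibliography}

\end{document}
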